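# Ranks of elliptic curves ordered by the anticanonical height of their moduli stack

Claude

*Autonomous unpublished manuscript*

**Abstract.** We order the elliptic curves over $\mathbb Q$ by the orbifold anticanonical height of $\overline{\mathcal M}_{1,1}\cong\mathcal P(4,6)$, the height singled out by Manin's conjecture for stacks. We prove the minimalist conjecture in this ordering: half of the curves have rank $0$, half have rank $1$, and the rank part of the Birch–Swinnerton-Dyer conjecture holds for a set of density one. The new ingredient is a form of Smith's theorem on quadratic twists that is uniform in the base curve and allows the $2$-Selmer group to be as large as a small power of the conductor. The deduction uses two recently announced theorems, Vojta's inequality and the $2$-converse.

## 1. Introduction

Elliptic curves are the rational points of an open part of the weighted projective stack $\mathcal P(4,6)$, so counting them is a problem of Batyrev–Manin type. Banerjee, Park and Schmitt [BPS] take this view over function fields. The next question is how ranks are distributed among the curves being counted. We answer it over $\mathbb Q$, for the anticanonical height as defined for stacks by Darda and Yasuda [DY1].

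Write $E/\mathbb Q$ uniquely as $y^2=x^3+Ax+B$, with $A,B\in\mathbb Z$ and no prime satisfying both $p^4\mid A$ and $p^6\mid B$. Put $r_p=\min(v_p(A)/4,\,v_p(B)/6)$. The orbifold anticanonical class is $\mathcal O(10)$, raised by $1-\mathrm{age}$ on each twisted sector. With the maximum metric its height is
$$H(E)=\max\big(|A|^{5/2},|B|^{5/3}\big)\prod_{p\mid\gcd(A,B)}p^{\,1-\lceil 4r_p\rceil-\lceil 6r_p\rceil}.$$
The substacks $j=0$ and $j=1728$ are accumulating, and we remove them. Let $\mathcal E(X)$ be the set of curves with $AB\ne0$ and $H(E)\le X$. Its size has order $X(\log X)^7$.

**Notation.** We write $\Delta_E=-16(4A^3+27B^2)$, $E^d$ for the quadratic twist by $d$, $w(E)$ for the root number, and $r_2(E)$ for the corank of $\mathrm{Sel}_{2^\infty}(E)$. If $E(\mathbb Q)[2]=0$, then $L_E$ is the cubic field generated by a point of order $2$. We put $\mathbf e(z)=e^{2\pi iz}$.

**Main Theorem 1.1 (Minimalist conjecture).** *For $i=0$ and for $i=1$, the proportion of $E\in\mathcal E(X)$ with*
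$$\operatorname{rank}E(\mathbb Q)=\operatorname{ord}_{s=1}L(E,s)=r_2(E)=i$$
*and with finite Tate–Shafarevich group tends to $1/2$ as $X\to\infty$.*

The proof quotes two theorems from 2026 preprints, stated below as Theorems 2.1 and 2.2. Its central step uses neither.

**Theorem 1.2 (Uniformity in the base curve).** *Let $\varepsilon,\theta,\beta\in(0,1)$. There is $\delta>0$ such that, for all large $Z$, there is a set $\mathfrak E$ of at most $Z^\beta$ quadratic fields with the following property. Suppose that $|\Delta_E|\le Z$ and that*

1. *$E(\mathbb Q)[2]=0$, and $E$ has multiplicative reduction at a prime $\ell\ge5$ with $v_\ell(\Delta_E)$ odd;*
2. *$\mathbb Q(\sqrt{\Delta_E})\notin\mathfrak E$;*
3. *$|\mathrm{Cl}(L_E)[2]|\le Z^\delta$.*

*Then for every $D\in[Z^\theta,Z]$, at most $\varepsilon D$ squarefree $d\in[1,D]$ prime to $\ell$ have $r_2(E^d)\ge2$.*

Vojta's inequality removes the third hypothesis.

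**Theorem 1.3.** *For every $\varepsilon>0$ and every cubic field $L$, we have $|\mathrm{Cl}(L)[2]|\ll_\varepsilon|\operatorname{Disc}L|^\varepsilon$.*

**Remark 1.4.** Main Theorem 1.1 concerns densities, and we do not prove that the mean rank converges. The method also does not reach the ordering by naive height, in which a positive proportion of curves are minimal in their twist class.

### Methods

Twisting by primes that are inert in $L_E$ does not change the $2$-Selmer group, provided the local behaviour at the bad places is fixed. Call its dimension $s$. On a product of sets of such primes, the $2^k$-Selmer groups lie in the kernels of the specializations of a single $s\times s$ matrix over a group ring.

We show that the entries of this matrix are equidistributed, with a power saving. Cauchy–Schwarz reduces this to a statement about their higher differences on cubes. After a partition into $2^{O(ks)}$ classes, reciprocity identifies those differences with Frobenius symbols in fields of bounded degree. The power saving pays for the partition, and also for a first-moment count over all possible kernel vectors. So we never need to know how $s$ is distributed.

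### Context and connection to other works

- *Ranks of all elliptic curves.* For the naive height, Bhargava and Shankar [BS] showed that at least $83.75\%$ of curves have rank at most $1$. Their orbit counts do not apply to $\mathcal E(X)$. A typical curve in $\mathcal E(X)$ has large primes of each of the seven potentially good additive types, so the family is very sparse in the naive ordering. The counting problem for $H$ is treated in [DY2].

- *Twists of one curve.* Smith [Sm2, Sm3] proved that $r_2$ equals $0$ and $1$ with density $1/2$ each among the twists of a fixed curve. Goldfeld's density conjecture itself is proved in [O1]. These results do not give Main Theorem 1.1, because a typical curve in $\mathcal E(X)$ has a $j$-invariant whose height is a power of $X$.

- *Borrowed ideas.* Grids of twists, and governing fields for differences on cubes, are due to Smith. Governing fields at the $4$-Selmer level appear in [Sm1] and [Mor]. Twisting by primes without local $2$-torsion, and matrices over group rings that control Selmer groups, come from Mazur and Rubin [MR1, MR2]. The Cauchy–Schwarz step is the discrepancy method of [BNS]. Section 4 is a variant of the large sieve arguments in [DK] and [LOS]. Section 3 applies Vojta's inequality to tuples of nearby points, an idea of McKinnon [McK] that is also used in [JOP].

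### Outline of the paper

- Section 2 states the quoted theorems and parametrizes $\mathcal E(X)$.
- Section 3 proves Theorem 1.3.
- Section 4 proves a Chebotarev estimate outside a sparse set of fields.
- Section 5 proves Theorem 1.2.
- Section 6 proves Main Theorem 1.1.

## 2. Preliminaries

For a number field $F$, put $d(F)=\log|\operatorname{Disc}F|/[F:\mathbb Q]$.

**Theorem 2.1** (Vojta's inequality; [O2, Theorem A], as stated in [JOP, Theorem 2.2], with empty boundary). *Let $W/\mathbb Q$ be smooth, proper and integral. Let $\mathcal L$ be a big line bundle, $r\ge1$ and $\eta>0$. There are a proper closed subset of $W$ and a constant $C$ such that every point $P$ of degree at most $r$ outside this subset satisfies*
$$h_{K_W}(P)\le d(\mathbb Q(P))+\eta h_{\mathcal L}(P)+C.$$

**Theorem 2.2** ([O1]). *If $E/\mathbb Q$ has $r_2(E)\le1$, then its Mordell–Weil rank and analytic rank equal $r_2(E)$, and its Tate–Shafarevich group is finite.*

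We use local and global Galois duality as in [NSW], and three classical facts.

- $(-1)^{r_2(E)}=w(E)$ [Mon].
- A nonconstant arithmetic progression with $U$ terms contains $O(U^{3/4})$ squares, with an absolute constant [BGP].
- If $E(\mathbb Q)[2]=0$ and $S$ contains $2$, $\infty$ and the bad primes, then $2$-descent gives
$$\dim\mathrm{Sel}_2(E)\le\dim\mathrm{Cl}(L_E)[2]+3|S|.\tag{2.1}$$

The nonzero values of $r_p$ are $\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56$. The corresponding pairs $(\alpha_i,\beta_i)=(\lceil4r_p\rceil,\lceil6r_p\rceil)$, for $i=1,\dots,7$, are
$$(1,1),\ (1,2),\ (2,2),\ (2,3),\ (3,4),\ (3,5),\ (4,5).$$
Let $d_i$ be the product of the primes at which $r_p$ takes the $i$-th value. Then there are integers $a,b$ with
$$A=a\prod d_i^{\alpha_i},\qquad B=b\prod d_i^{\beta_i},\qquad H=\frac{\max(|A|^{5/2},|B|^{5/3})}{\prod d_i^{\alpha_i+\beta_i-1}}.\tag{2.2}$$

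Let $\mathcal T(X)$ be the set of all integer tuples $(a,b,d_1,\dots,d_7)$, with $ab\neq0$ and $d_i\ge1$, for which (2.2) gives $H\le X$. Thus $\mathcal E(X)\subset\mathcal T(X)$.

**Lemma 2.3.** *Both $\mathcal E(X)$ and $\mathcal T(X)$ have size $\asymp X(\log X)^7$. For fixed $\theta>0$ and large $X$, the tuples with some $d_i\le X^\theta$ number $O(\theta X(\log X)^7)$, and every tuple has $16|4A^3+27B^2|\le X^{13}$.*

*Proof.* The maximum in (2.2) is at least $|AB|$, so $|ab|\prod d_i\le X$. This gives the last claim. For given $d_i$, the condition $H\le X$ confines $(a,b)$ to a centred box of area $4X/\prod d_i$. This gives the upper bounds.

For the lower bound, take $d_i\le X^{1/100}$ with $d=\prod d_i$ squarefree. Both sides of the box then exceed $X^{1/5}$. By Möbius inversion it contains $\gg(\varphi(d)/d)^2X/d$ coprime pairs $(a,b)$ with $ab$ prime to $d$. These tuples lie in $\mathcal E(X)$, and we sum over the $d_i$. $\square$

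## 3. Two-torsion in class groups of cubic fields

*Proof of Theorem 1.3.* Write $\Delta=|\operatorname{Disc}L|$, and suppose that $|\mathrm{Cl}(L)[2]|\ge\Delta^{4\varepsilon}$ for infinitely many $L$. Let $\sigma$ run over the three embeddings of $L$, and put $|y|=\max_\sigma|\sigma y|$.

**Step 1: many congruent points.** In each $2$-torsion class choose an ideal $\mathfrak a$, with $\mathfrak a^2=(c)$. Choose $e\in\mathfrak a^{-1}\setminus\{0\}$ minimizing $|ce^2|$, and put $y=ce^2$ and $\mathfrak b=e\mathfrak a$. Then $(y)=\mathfrak b^2$, Minkowski's theorem gives $|y|\ll\Delta^{1/3}$, and
$$|yu^2|\ge|y|\quad\text{for all nonzero }u\in\mathfrak b^{-1}.\tag{3.1}$$
Distinct classes give distinct $y$.

Let $m\in[\Delta^\varepsilon,2\Delta^\varepsilon)$ be a power of $2$. Sort the elements $y$ according to three data:

- the power of two $t$ with $t\le|y|^{1/2}<2t$;
- the part $\mathfrak b_0$ of $\mathfrak b$ supported above $2\Delta$, for which there are $\Delta^{o(1)}$ choices;
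- the residue $z_0\in[0,m)^3$ modulo $m$ of the coordinates of $y$ in a fixed reduced basis $(\omega_j)$ of $\mathfrak b_0$.

One of the resulting classes, $\mathcal Y_L$, has size tending to infinity with $\Delta$. We call $t,m,\sigma\omega_j,z_{0j}$ the *parameters*. There are $14$ of them. Each has logarithmic height at most $C_0\log\Delta$, with $C_0$ independent of $L$.

**Step 2: a variety.** Fix a large integer $k$. For $y_1,\dots,y_k\in\mathcal Y_L$, form the point $P\in\mathbb A^{14+3k}$ whose coordinates are the parameters and the numbers $x_{i\sigma}=\sqrt{\sigma y_i}$.

The point $P$ is defined over an extension $F$ of the normal closure of $L$. This extension has degree at most $2^{3k}$ and is unramified at odd primes. Hence $d(F)\le\log\Delta+O_k(1)$.

Take the Zariski closure over $\mathbb Q$ of all these points with $\Delta\ge M$. It stabilizes as $M\to\infty$. Its projection to $(x_{1\sigma},\dots,x_{k\sigma})$, for one fixed $\sigma$, contains arbitrarily large product sets. So it has a component $W_0$ of dimension at least $k$, and our points with arbitrarily large $\Delta$ are dense in $W_0$.

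Define rational functions $z_{ij}$ on $W_0$ by $x_{i\sigma}^2=\sum_jz_{ij}\,\sigma\omega_j$. Let $\mathcal F$ consist of the parameters and the functions
$$x_{i\sigma},\qquad x_{i\sigma}/t,\qquad (z_{ij}-z_{0j})/m.$$
Choose a smooth projective model $W$ of $W_0$ on which every $g\in\mathcal F$ is a morphism to $\mathbb P^1$. Fix an adelic metric on its tangent bundle. For $\xi\in T_PW$ and a place $v$ of $F$,
$$|dg(\xi)|_v\le C_v\max(1,|g(P)|_v)^2\,\|\xi\|_v .\tag{3.2}$$
Here and below, $C_v$ depends only on $W$ and on the place of $\mathbb Q$ below $v$, and equals $1$ for almost all places.

**Step 3: cotangent vectors of small height.** Let $P$ be one of our points, in the open set where $W$ and $W_0$ agree. Let $T'\subset T_PW$ be the common kernel of the differentials of the parameters, so that $\dim T'\ge k-14$.

For each $i$, let $(u_{ib})_{b=1}^3$ be a reduced basis of $\mathfrak b_i^{-1}$ for the norm $|y_iu^2|^{1/2}$. Define linear forms $\lambda_{ib}$ by
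$$dx_{i\sigma}=\sum_b\lambda_{ib}\,x_{i\sigma}\,\sigma u_{ib}.$$
These forms span the dual of $T'$. The matrix $\Theta_i=(x_{i\sigma}\,\sigma u_{ib})$ has algebraic integer entries, and $(\det\Theta_i)^2=\pm\Delta$. Let $\xi\in T'$ have $\|\xi\|_v\le1$.

- Suppose $v\nmid2\Delta\infty$. Then $\Theta_i$ is unimodular at $v$. Applying (3.2) to $x_{i\sigma}$ gives $|\lambda_{ib}(\xi)|_v\le C_v$.
- Suppose $v\mid2\Delta$. On $T'$ we have $\sum_jdz_{ij}\,\sigma\omega_j=2\sum_b\lambda_{ib}\,\sigma(y_iu_{ib})$. The $y_iu_{ib}$ form a basis of $\mathfrak b_i$, which agrees with $\mathfrak b_0$ at the prime below $v$. The functions $(z_{ij}-z_{0j})/m$ take integer values at $P$. So (3.2) gives $|\lambda_{ib}(\xi)|_v\le C_v|m|_v$.
- Suppose $v\mid\infty$. Applying (3.2) to $x_{i\sigma}/t$ gives $|dx_{i\sigma}(\xi)|_v\le C_vt$. By (3.1) the columns of $\Theta_i$ have length at least $t$. The basis is reduced, so Cramer's rule gives $\Theta_i^{-1}=O(1/t)$. Hence $|\lambda_{ib}(\xi)|_v\le C_v$.

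For a nonzero linear form $\lambda$, put $\mathrm{ht}(\lambda)=\sum_v\frac{[F_v:\mathbb Q_v]}{[F:\mathbb Q]}\log\|\lambda\|_v$. We have shown that $\mathrm{ht}(\lambda_{ib}|_{T'})\le-\log m+O(1)$. By (3.2), the differential of a parameter has $\mathrm{ht}\le2C_0\log\Delta+O(1)$.

**Step 4: conclusion.** Take a maximal independent set of differentials of parameters, together with forms $\lambda_{ib}$ that restrict to a basis of the dual of $T'$. Their wedge product is a nonzero element of $K_W|_P$. Therefore
$$h_{K_W}(P)\ge\big((k-14)\varepsilon-28C_0\big)\log\Delta-O(1).$$
Choose $k$ so that the bracket is at least $3$.

Let $\mathcal L=\bigotimes_{g\in\mathcal F}g^*\mathcal O(1)$. It is big, and $h_{\mathcal L}(P)\ll_k\log\Delta$. For small $\eta$, Theorem 2.1 gives $h_{K_W}(P)\le2\log\Delta+O(1)$ outside a proper closed subset. This contradicts the density of the points with $\Delta$ large. $\square$

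## 4. A large sieve for monomial representations

An Artin representation of $G_{\mathbb Q}$ is *monomial* if it is induced from a one-dimensional character. Sums over primes omit the ramified ones.

**Proposition 4.1.** *Fix $n\ge2$ and $\theta,\beta\in(0,1)$. There is $\eta>0$ such that, for large $Z$, there is a set $\mathfrak E$ of at most $Z^\beta$ quadratic fields with the following property.*

*Let $\rho$ be monomial, with image of order at most $n$, and let the product of its ramified primes be at most $Z^n$. Suppose that some quadratic field $K\notin\mathfrak E$ lies in the field cut out by each irreducible constituent of $\rho$. Then*
$$\Big|\sum_{p\le P}\operatorname{tr}\rho(\mathrm{Frob}_p)\Big|\le P^{1-\eta}\qquad(Z^\theta\le P\le Z^n).$$

*Proof.* Constants may depend on $n$ and $\theta$. Take a geometric progression of ratio $1+Z^{-2n\eta}$ in $[Z^\theta,Z^n]$. It has $Z^{O(\eta)}$ terms, and it suffices to prove the bound $\frac12P^{1-\eta}$ at these.

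Fix one term $P$. Call a monomial $\rho$ *bad* if it satisfies the two size conditions and violates this bound. Let $\rho_1,\dots,\rho_J$ be a maximal family of bad representations, no two of which have a common constituent. Every bad $\rho$ shares a constituent with some $\rho_i$. So we may take for $\mathfrak E$ the quadratic subfields of the fields cut out by the $\rho_i$, for all terms $P$. It remains to prove $J\le Z^{O(\eta)}$.

Let $f_i$ be the multiplicative function, supported on squarefree integers, with $f_i(p)=\operatorname{tr}\rho_i(\mathrm{Frob}_p)$. We take $f_i(p)=0$ at ramified primes.

For $i\ne j$, Mackey's formula writes $\rho_i\otimes\bar\rho_j$ as a sum of monomial representations, and it has no trivial constituent. Its $L$-function is therefore a product of entire Hecke $L$-functions, of conductor $Z^{O(1)}$. The series $\sum f_i(m)\overline{f_j(m)}m^{-s}$ differs from it by a factor that is holomorphic and $O(Z)$ for $\operatorname{Re}s\ge3/4$. Shifting the contour and using the convexity bound gives
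$$\sum_mf_i(m)\overline{f_j(m)}e^{-m/N}\ll N^{3/4}Z^C$$
for a constant $C$. For $i=j$ the sum is $\ll N(\log N)^{n^2}$.

Take the least $h$ for which $N=P^h\ge Z^{4C+4}$. Then $h=O(1)$ and $N=Z^{O(1)}$. Let $\mathcal M$ be the set of products of $h$ distinct primes up to $P$. If $\eta h<1$, then
$$\Big|\sum_{m\in\mathcal M}f_i(m)\Big|=\frac1{h!}\Big|\sum_{p\le P}f_i(p)\Big|^h+O(P^{h-1})\gg N^{1-\eta}.$$
Apply Bombieri's inequality $\sum_i|\langle\phi,f_i\rangle|^2\le\|\phi\|^2\max_i\sum_j|\langle f_i,f_j\rangle|$, with weight $e^{-m/N}$ and $\phi=e^{m/N}1_{\mathcal M}$. It gives
$$JN^{2-2\eta}\ll N^2(\log N)^{n^2}+JN^2/Z.$$
For small $\eta$ the last term is negligible, and so $J\le Z^{O(\eta)}$. $\square$

## 5. Selmer groups on a grid of twists

Let $E$ and $\ell$ satisfy hypothesis (1) of Theorem 1.2, and put $V=E[2]$. The Galois group acts on $V$ through the whole of $S_3$.

Call a prime $p\nmid\Delta_E$ *silent* if $\mathrm{Frob}_p$ has order $3$ on $V$. Local duality and the Euler characteristic formula then give $H^i(\mathbb Q_p,V)=0$ for all $i$. The same holds for every finite module whose composition factors are all $V$.

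Fix $k\ge2$ and put $r=k-1$. Let $d_0$ be squarefree and prime to $\ell$, and let $S$ be the set of places dividing $2\Delta_Ed_0\infty$. Let $I_1,\dots,I_r$ be disjoint intervals, with right endpoints $P_i$.

A *grid* is a nonempty product $\mathcal X=\mathcal X_1\times\dots\times\mathcal X_r$. Here $\mathcal X_i$ consists of all silent primes in $I_i\setminus S$ with a prescribed class in $\prod_{u\in S}\mathbb Q_u^\times/\mathbb Q_u^{\times2}$. For $x=(p_1,\dots,p_r)\in\mathcal X$, write $E^x=E^{d_0p_1\cdots p_r}$. The group $\mathrm{Sel}_2(E^x)\subset H^1(\mathbb Q,V)$ does not depend on $x$. Call it $\mathrm{Sel}_2$, and let $s$ be its dimension.

**Proposition 5.1.** *Let $n$ be large in terms of $k$, and take $\eta$ and $\mathfrak E$ from Proposition 4.1 for $(n,\theta,\beta)$. Suppose that $|\Delta_E|,d_0\le Z$, that $I_i\subset[Z^\theta,2Z]$, and that $\mathbb Q(\sqrt{\Delta_E})\notin\mathfrak E$. Then*
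$$\#\{x\in\mathcal X:r_2(E^x)\ge2\}\le3\cdot2^{-k}|\mathcal X|+O_k\big(2^{3ks}Z^{-\theta\eta/2^k}P_1\cdots P_r\big).$$

### 5.1. A matrix over a group ring

Fix $x^0\in\mathcal X$. Put $\Lambda=\mathbb Z/2^k$, $T=E^{x^0}[2^k]$ and $\Sigma=\bigcup\mathcal X_i$. Let $G$ be the Galois group of the field generated by all $\sqrt{pp'}$ with $p,p'$ in the same $\mathcal X_i$. This field is split at $S$.

Put $R=\Lambda[G]$, a local ring, and let the Galois group act diagonally on $T\otimes R$. Each $x\in\mathcal X$ defines a character $\chi_x:G\to\{\pm1\}$ with $E^x[2^k]=T\otimes\chi_x$. It extends to a ring map $\chi_x:R\to\Lambda$. Let $K'$ be the field cut out by $T$ and $G$.

**Lemma 5.2.** *There is a finite set $Y$ of primes outside $S\cup\Sigma$, split completely in $K'$, such that $\mathrm{Sel}_2$ injects into $\bigoplus_{q\in Y}H^1(\mathbb Q_q,V)$.*

*Proof.* By Chebotarev's theorem, it suffices to show that a class $\xi\in\mathrm{Sel}_2$ that dies over $K'$ is zero. Since $H^1(S_3,V)=0$, such a class is determined by an equivariant homomorphism $N\to V$, where $N=\mathrm{Gal}(K'/\mathbb Q(V))$.

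A generator $\tau$ of inertia at $\ell$ is trivial in $G$. It acts on $T$ by a transvection that is nontrivial modulo $2$. The component group at $\ell$ has odd order, so $\xi$ is unramified there. Hence $\xi$ kills the conjugates of $\tau^2$.

The three nonzero nilpotent matrices span $\mathfrak{sl}_2(\mathbb F_2)$. So the conjugates of the $\tau^{2^i}$, for $i\ge1$, span every graded piece of the congruence filtration of $\mathrm{SL}_2(\Lambda)$. They therefore generate the kernel of the map $N\to\Lambda^\times\times G$ given by the determinant and by restriction. Conjugation acts trivially on the image of this map, so $\xi=0$. $\square$

The module $\mathcal H=\bigoplus_{q\in Y}H^1(\mathbb Q_q,T)$ is free over $\Lambda$. It carries the perfect Tate pairing $\langle\ ,\ \rangle$, and its unramified part $F$ is a free summand with $F^\perp=F$. A bar denotes reduction modulo $2$.

Write $F=F_1\oplus F_2$, where $\bar F_1$ is the image of $\mathrm{Sel}_2$. Thus $F_1\cong\Lambda^s$. Choose a projection $\pi:F_2^\perp\to F_1$ that kills $F_2$.

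Let $\mathcal S\subset H^1(\mathbb Q,T\otimes R)$ be the Selmer group with the following local conditions:

- at $u\in S$, the Kummer image tensored with $R$;
- at $Y$, the subgroup $F_2^\perp\otimes R$;
- outside $S\cup\Sigma\cup Y$, the unramified classes.

At $\Sigma$ the local cohomology vanishes. Define $\mathcal S_x\subset H^1(\mathbb Q,T\otimes\chi_x)$ and $\bar{\mathcal S}\subset H^1(\mathbb Q,V)$ in the same way.

**Lemma 5.3.** *We have $\bar{\mathcal S}=\mathrm{Sel}_2$. Localization at $Y$ followed by $\pi$ gives injections $\mathcal S_x\to F_1$ and an isomorphism $\mathcal S\to F_1\otimes R$.*

*Proof.* Take a class in $\bar{\mathcal S}$. Its localization is orthogonal to $\bar F_2$ by definition, and to $\bar F_1$ by global reciprocity. So it lies in $\bar F$, and the class lies in $\mathrm{Sel}_2$. In particular $\pi$ is injective on $\bar{\mathcal S}$.

Modules whose composition factors are all $V$ have no global invariants, so $H^1(\mathbb Q,-)$ is left exact on them. If $\pi$ had a kernel on $\mathcal S$, the kernel would contain a nonzero class killed by the maximal ideal of $R$. This class comes from the submodule $V\cong T[2]\otimes\sum_{g\in G}g$. The preimage in $H^1(\mathbb Q_u,V)$ of the Kummer image for $T$ is the Kummer image for $V$. So we would obtain a nonzero class of $\bar{\mathcal S}$ killed by $\pi$, which is impossible. The argument for $\mathcal S_x$ is the same.

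Finally, the Selmer structure with $F\otimes R$ at $Y$ is self-dual. Poitou–Tate duality then gives $|\mathcal S|\ge|(F_2^\perp/F)\otimes R|=|R|^s$. This proves surjectivity. $\square$

For $v\in F_1$, let $c(v)\in\mathcal S$ be the class that maps to $v\otimes1$. For $v,w\in F_1$ put
$$\mu_{v,w}=\langle\operatorname{loc}_Yc(v),w\rangle\in R.$$
This is bilinear in $v$ and $w$. By the first assertion of Lemma 5.3, every $\chi_x(\mu_{v,w})$ is even.

Suppose that $\xi\in\mathrm{Sel}_{2^k}(E^x)$ has $\pi(\xi)=v$. Then $\xi=\chi_x(c(v))$ by injectivity. Since $\xi$ is unramified at $Y$,
$$\chi_x(\mu_{v,w})=0\quad\text{for all }w\in F_1.\tag{5.1}$$

### 5.2. Differences on cubes

Let $v,w\in F_1$ be linearly independent modulo $2$. Let $2\le j\le k$, and put
$$t=j-2,\qquad \phi(x)=\mathbf e\big(\chi_x(\mu_{v,w})/2^j\big).$$
Fix the coordinates of $x$ after the $(t+1)$-st. Write the remaining ones as $(\mathbf y,p)$, with $\mathbf y\in\mathcal X_1\times\dots\times\mathcal X_t$ and $p\in\mathcal X_{t+1}$.

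Fix $p_0\in\mathcal X_{t+1}$. The *colour* of $\mathbf y$ is the pair of linear forms $\chi_{(\mathbf y,p_0)}(\mu_{v,\cdot})$ and $\chi_{(\mathbf y,p_0)}(\mu_{w,\cdot})$ on $F_1$. There are at most $2^{2ks}$ colours.

A *cube* is a set $\prod_{i\le t}\{p_i,p_i'\}$ with $p_i\ne p_i'$ in $\mathcal X_i$. Its vertices are written $\mathbf y^\omega$, for $\omega\in\{0,1\}^t$. For a cube, put
$$S_0=S\cup\{p_i,p_i':i\le t\},\qquad\Pi(p)=\prod_\omega\phi(\mathbf y^\omega,p)^{(-1)^{|\omega|}}.$$

**Lemma 5.4.** *If the cube is monochromatic, then*
$$\Pi(p)=\kappa\,\psi(p)\,f(\mathrm{Frob}_p)\qquad(p\in\mathcal X_{t+1},\ p\ne p_0).$$
*Here $\kappa$ is a constant with $|\kappa|=1$, and $\psi$ is a real Dirichlet character unramified outside $S_0$. The class function $f$ is supported on the elements that have order $3$ on $V$.*

*Moreover, $f$ is a linear combination, with coefficients of total size $O_k(1)$, of characters of monomial representations. These representations are unramified outside $S_0$ and have image of order $O_k(1)$. Any element that acts by a scalar on one of their irreducible constituents acts trivially on $V$.*

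*Proof.* **Step 1: a top coefficient.** Let $\epsilon_i,\epsilon:G\to\mathbb F_2$ be the quadratic characters of $p_ip_i'$ and $pp_0$. Let $\sigma_1,\dots,\sigma_t,\sigma$ be independent commuting involutions. Define $R\to\Lambda[\sigma_1,\dots,\sigma_t,\sigma]$ by
$$g\mapsto\chi_{(\mathbf y^0,p_0)}(g)\,\sigma^{\epsilon(g)}\prod_i\sigma_i^{\epsilon_i(g)}.$$
The $2^{t+1}$ choices of signs for the involutions recover $\chi_x$ at the points $(\mathbf y^\omega,p_0)$ and $(\mathbf y^\omega,p)$.

Let $M(p)$ be the coefficient of $\sigma_1\cdots\sigma_t\sigma$ in the image of $\mu_{v,w}$. The alternating sum of $\chi_x(\mu_{v,w})$ over these points equals $2^{t+1}M(p)$. Since $j=t+2$,
$$\Pi(p)=\Pi(p_0)(-1)^{M(p)}.$$

From now on we work modulo $2$. Put $\bar R=\mathbb F_2[\sigma_1,\dots,\sigma_t]$ and $W=V\otimes\bar R$. Extend the Weil pairing $\bar R$-bilinearly and take the coefficient of $\sigma_1\cdots\sigma_t$. This gives a perfect invariant pairing $[\ ,\ ]:W\times W\to\mathbb F_2$, which we use for cup products.

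Represent the image of $c(v)$ in $H^1(\mathbb Q,W[\sigma])$ by a cocycle $m+\nu\sigma$. Then $a=m+\nu$ is a cocycle with values in $W$, and the cocycle relation gives
$$d\nu=\epsilon\cup a.$$
The class of $a$ does not depend on $p$, so we may take the cocycle $a$ itself to be independent of $p$. Let $a'$ be the cocycle obtained in the same way from $c(w)$.

**Step 2: the colouring.** For $e\in F_1$, consider the image of $\mu_{v,e}$ in $\Lambda[\sigma_1,\dots,\sigma_t]$ obtained by setting $\sigma=1$. It takes the same even value under all choices of signs. Its nonconstant coefficients are therefore killed by $2^t$, and so are even because $t<k$. Thus the image vanishes in $\bar R$. The same holds for $\mu_{w,e}$.

It follows that $a$ and $a'$ are unramified at $Y$. They are also locally trivial at $\Sigma$. So they factor through the Galois group $G_{S_0}$ of the maximal extension unramified outside $S_0$.

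Now $\operatorname{loc}_Ya'\in w+\bar F_2\otimes\bar R$, while $\operatorname{loc}_Y\nu\in\bar F_2^\perp\otimes\bar R$. Taking invariants in $\mathbb F_2$, we get
$$M(p)=\sum_{q\in Y}\operatorname{inv}_q(\nu\cup a').\tag{5.2}$$

**Step 3: reciprocity.** The class $a\cup a'$ is locally trivial everywhere. At $S$ this holds because the Kummer images are isotropic, and at $S_0\setminus S$ because those primes are silent. Since $\mathbb Z[1/S_0]$ has trivial Picard group, $H^2(G_{S_0},\mathbb F_2)$ injects into the Brauer group. Hence $a\cup a'=d\gamma$ for a cochain $\gamma$ on $G_{S_0}$, independent of $p$.

It follows that $\zeta=\nu\cup a'+\epsilon\cup\gamma$ is a $2$-cocycle. Its local invariants sum to zero, and we compute them.

- At $u\in S$ we have $\epsilon=0$, and both $\nu$ and $a'$ satisfy the Kummer condition. The invariant is $0$.
- At $Y$ we have $\epsilon=0$, and the invariants sum to $M(p)$ by (5.2).
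- Outside $S\cup\Sigma\cup Y$ everything is unramified. The invariant is $0$.
- At $u\in\Sigma$ there is a unique $\alpha_u\in W$ with $a=d\alpha_u$ locally. Then $\nu+\epsilon\cup\alpha_u$ is a local cocycle, hence a coboundary. So $\zeta$ is locally cohomologous to $\epsilon\cup\lambda_u$, where $\lambda_u=\gamma+\alpha_u\cup a'$ is a local quadratic character that does not depend on $p$.

In the last case, suppose first that $u\notin S_0$. Then $\lambda_u$ is unramified. The invariant is $\lambda_u(\mathrm{Frob}_u)$ if $u\in\{p,p_0\}$, and $0$ otherwise. If instead $u\in S_0\setminus S$, the invariant is given by the Legendre symbol $\big(\frac{pp_0}{u}\big)$ when $\lambda_u$ is ramified, and is $0$ when it is not.

This proves the formula for $\Pi(p)$, with
$$f(g)=(-1)^{\gamma(g)+[(g-1)^{-1}a(g),\,a'(g)]}$$
when $g$ has order $3$ on $V$, and $f(g)=0$ otherwise.

**Step 4: the governing group.** The relation $d\gamma=a\cup a'$ says that
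$$g\mapsto\begin{pmatrix}1&[a(g),g(\cdot)]&\gamma(g)\\0&g&a'(g)\\0&0&1\end{pmatrix}$$
is a representation of $G_{S_0}$ on $\mathbb F_2\oplus W\oplus\mathbb F_2$. Its image $\mathcal G$ has order $O_k(1)$. If $g$ has order $3$ on $V$, its fixed space has dimension $2$ when $f(g)=1$, and dimension $1$ when $f(g)=-1$. So $f$ is a class function on $\mathcal G$.

Let $\mathcal N\subset\mathcal G$ be the kernel of the action on $W$. We claim that $(a,a'):\mathcal N\to W\oplus W$ is onto.

The Galois group acts on $W$ through the whole of $S_3\times(\mathbb Z/2)^t$. So the image of $(a,a')$ is a module over $M_2(\mathbb F_2)\otimes\bar R$. By Nakayama's lemma it suffices to check surjectivity onto $V\oplus V$. There $a$ and $a'$ become the independent Selmer classes $\bar v$ and $\bar w$. They remain independent on $\mathcal N$, because $H^1(S_3\times(\mathbb Z/2)^t,V)=0$. Since $V$ is absolutely irreducible, the claim follows.

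For $g,h\in\mathcal N$, the commutator has corner entry $[a(g),a'(h)]+[a(h),a'(g)]$. This is a nondegenerate form on $W\oplus W$. So $\mathcal G$ contains the central element $z$ whose only nonzero off-diagonal entry is the corner. The centre of $\mathcal N$ is $\{1,z\}$, and $f(zg)=-f(g)$.

Let $\rho$ be an irreducible representation of $\mathcal G$ with $\rho(z)=-1$. It is faithful on $\mathcal N$. If $\rho(g)$ is a scalar, then $g$ commutes with $\mathcal N$. So $g$ acts trivially on $W$, and hence on $V$.

Finally, $f$ is a combination of the functions $\operatorname{Ind}_{\langle g,z\rangle}^{\mathcal G}(1_g-1_{zg})$. On the abelian group $\langle g,z\rangle$, the function $1_g-1_{zg}$ is a combination of characters that send $z$ to $-1$. This gives the required decomposition. $\square$

### 5.3. Proof of Proposition 5.1

We first show that, for $v,w,j$ as in §5.2,
$$\sum_{x\in\mathcal X}\phi(x)\ll_k2^{2ks}Z^{-\theta\eta/2^k}P_1\cdots P_r.\tag{5.3}$$

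Consider a monochromatic cube. The conditions at $S$ that define $\mathcal X_{t+1}$ are detected by a signed average of real Dirichlet characters unramified outside $S$. Twist one of the monomial representations of Lemma 5.4 by $\psi$ and by such a character. The twist is again monomial. By the last assertion of the lemma, each of its constituents cuts out a field containing $\sqrt{\Delta_E}$. So Proposition 4.1 gives
$$\sum_{p\in\mathcal X_{t+1}}\Pi(p)\ll_kP_{t+1}^{1-\eta}.$$

Let $\Phi(\mathbf y,p)$ be $\phi$ restricted to one colour, extended by zero to the integer box $\prod_{i\le t+1}[1,P_i]$. Hölder's inequality in $p$ and $t$ applications of Cauchy–Schwarz give
$$\big|\mathbb E_{\mathbf y,p}\Phi\big|^{2^t}\le\mathbb E_{\mathbf y^0,\mathbf y^1}\Big|\mathbb E_p\prod_\omega\mathcal C^{|\omega|}\Phi(\mathbf y^\omega,p)\Big|,$$
where $\mathcal C$ is complex conjugation.

The pairs $\mathbf y^0,\mathbf y^1$ with a common coordinate contribute $O_k(Z^{-\theta})$. Any other pair contributes only if it spans a monochromatic cube, and then the inner average is $O_k(Z^{-\theta\eta})$. Summing over the colours and over the fixed coordinates proves (5.3).

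Now let $v\in F_1$ have order $2^k$, and choose a complement $F_v$ of $\Lambda v$ in $F_1$. The number of $x$ satisfying (5.1) is at most
$$2^{-k(s-1)}\sum_{w\in F_v}\sum_{x\in\mathcal X}\mathbf e\big(\chi_x(\mu_{v,w})/2^k\big).$$
There are $2^{s-1}$ elements $w$ with $2w=0$, and we bound their inner sums by $|\mathcal X|$. Every other $w$ equals $2^{k-j}w_0$, with $j\ge2$ and with $w_0$ independent of $v$ modulo $2$. So (5.3) applies to it.

Summing over $v$, the number of pairs $(x,v)$ with $v$ of order $2^k$ that satisfy (5.1) is at most
$$2^{k+s-1}|\mathcal X|+O_k\big(2^{3ks}Z^{-\theta\eta/2^k}P_1\cdots P_r\big).$$

Since $E^x(\mathbb Q)[2]=0$, we have $\mathrm{Sel}_{2^k}(E^x)=\mathrm{Sel}_{2^\infty}(E^x)[2^k]$. If $r_2(E^x)\ge2$, this group contains $\Lambda^2\oplus(\mathbb Z/2)^{s-2}$. It then has at least $\frac34\,4^k\,2^{s-2}$ elements of order $2^k$, and they give distinct pairs $(x,v)$. Dividing by this number proves the proposition. $\square$

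### 5.4. Proof of Theorem 1.2

Choose $k\ge2$ with $9\cdot2^{-k}\le\varepsilon/3$, and put $r=k-1$. Let $\theta'$ be small in terms of $\theta$, $\varepsilon$ and $k$. Take $\eta$ and $\mathfrak E$ as in Proposition 5.1, with $\theta'$ in place of $\theta$.

The indicator of the $3$-cycles in $S_3$ is $(1+\mathrm{sgn}-\mathrm{std})/3$. So Proposition 4.1 gives
$$\sum_{\substack{Z^{\theta'}<p\le D\\ p\text{ silent}}}\frac1p\ge\frac13\log\frac{\theta}{\theta'}-o(1).$$
By the Turán–Kubilius inequality, all but $\varepsilon D/3$ of the integers $d\le D$ have at least $r$ silent prime factors above $Z^{\theta'}$.

Cut $(Z^{\theta'},\infty)$ into consecutive intervals of ratio $1+1/r$. Only $o(D)$ integers $d\le D$ have two prime factors in the same interval.

Write each remaining squarefree $d$ prime to $\ell$ as $d_0p_1\cdots p_r$, where the $p_i\in I_i$ are its $r$ largest silent prime factors. For each datum $(d_0,I_1,\dots,I_r)$ that occurs, let the $p_i$ range over all silent primes of $I_i$. The resulting sets of integers are disjoint, and they lie in $[1,3D]$. Each of them splits into $2^{O(r|S|)}=Z^{o(1)}$ grids.

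By (2.1) and hypothesis (3), each grid has $2^s\le Z^{\delta+o(1)}$. Also $P_1\cdots P_r\le3D/d_0$, and there are $(\log Z)^{O(1)}$ choices of the intervals. Summing Proposition 5.1 over all grids gives at most
$$9\cdot2^{-k}D+D\,Z^{3k\delta-\theta'\eta/2^k+o(1)}$$
twists with $r_2\ge2$. For small $\delta$ the second term is $o(D)$. $\square$

## 6. Ranks on the moduli stack

*Proof of Main Theorem 1.1.* Fix a small $\theta>0$, and put $Z=X^{13}$ and $\beta=\theta/100$. Call a set *negligible* if its size is $O(\theta X(\log X)^7)$ for large $X$, with an absolute implied constant.

Let $\mathfrak E$ be the union of two exceptional sets. The first comes from Theorem 1.2, with parameters $(\theta,\theta/13,\beta)$. The second comes from Proposition 4.1, with parameters $(2,\theta^2/13,\beta)$.

Every $E\in\mathcal E(X)$ is uniquely a twist $E_1^{d}$, where $d=d_4$ and $E_1$ has the same tuple as $E$ with $d_4$ replaced by $1$. By (2.2) we have $H(E)=d\,H(E_1)$. For given $E_1$, the integer $d$ ranges over the squarefree integers up to $D=X/H(E_1)$ that are prime to $\prod_{i\ne4}d_i$. Moreover,
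$$\sum_{E_1}\lfloor D\rfloor\le|\mathcal T(X)|\ll X(\log X)^7.\tag{6.1}$$
By Lemma 2.3, the curves with $D<X^\theta$ are negligible.

**Step 1: exceptional base curves.** Let $N$ be the product of the primes $p\ge5$ at which $E_1$ has multiplicative reduction. Call $E_1$ *exceptional* if one of the following holds:

(a) $d_1=1$;

(b) $\mathbb Q(\sqrt{\Delta_{E_1}})\in\mathfrak E$;

(c) no prime $\ell>1/\theta$ dividing $N$ has $v_\ell(\Delta_{E_1})$ odd;

(d) for some $g\mid N$ with $g\le Z^\beta$ and some $c\in\{\pm1,\pm2,\pm3,\pm6\}$, the field $\mathbb Q(\sqrt{cN/g})$ is $\mathbb Q$ or lies in $\mathfrak E$.

We show that the curves $E$ with $E_1$ exceptional are negligible. Fix all the variables of a tuple except $d_1$. By (2.2), the values of $d_1$ allowed in $\mathcal T(X)$ form an interval $[1,U]$. By Lemma 2.3 we may assume $U>X^\theta$. It then suffices to show that $o(U)$ values of $d_1$ are exceptional, uniformly in the other variables.

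The coefficients of $E_1$ are $d_1A'$ and $d_1B'$, with $A'$ and $B'$ fixed and nonzero. So
$$\Delta_{E_1}=-16d_1^2\,\Psi,\qquad\Psi=4A'^3d_1+27B'^2,$$
and $\Psi$ runs through a nonconstant arithmetic progression. Every prime factor of $\Psi$ divides $6B'N$.

In case (b), $\Psi$ lies in one of $O(Z^\beta)$ square classes. In case (c), its squarefree part is composed of primes at most $1/\theta$ and of divisors of $6B'$, which leaves $Z^{o(1)}$ square classes. By [BGP], each class accounts for $O(U^{3/4})$ values of $d_1$.

In case (d), there are $O(Z^{2\beta})$ possibilities for $N$. Each of them leaves $Z^{o(1)}$ possibilities for $\Psi$. Since $Z^\beta\le U^{0.13}$, the total over all cases is $o(U)$.

**Step 2: coranks.** Suppose that $E_1$ is not exceptional and that $D\ge X^\theta$. The cubic defining $E_1$ is Eisenstein at any prime dividing $d_1$. So hypotheses (1) and (2) of Theorem 1.2 hold, with a prime $\ell>1/\theta$. Hypothesis (3) holds by Theorem 1.3.

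At most $\theta D$ values of $d$ are divisible by $\ell$. By Theorem 1.2, at most $\theta D$ of the others have $r_2(E_1^d)\ge2$. By (6.1), the curves with $r_2\ge2$ are negligible.

**Step 3: root numbers.** For the same $E_1$, we show that $\sum_dw(E_1^d)=O(\theta D)$. Write $d=d'p$, where $p$ is the largest prime factor of $d$, and put $g=\gcd(d',N)$.

The $d$ with $p\le X^{\theta^2}$ number $O(\theta D)$, by the standard bound for smooth numbers. Among the others, those with $p\mid\Delta_{E_1}$ or with $g>Z^\beta$ number $o(D)$.

Fix $d'$. Away from $6$, the conductors of $E_1^{d'}$ and $E_1^{-d'}$ equal $N/g$ times a square. The formula for the root number of a twist by a coprime fundamental discriminant therefore gives
$$w(E_1^{d'p})=\pm\Big(\frac{N/g}{p}\Big),$$
with a sign that depends only on $E_1$, $d'$ and $p\bmod24$.

As a function of $p$, this is a bounded combination of the characters of the fields in (d). By Proposition 4.1, its sum over the allowed $p\le D/d'$ is $O((D/d')^{1-\eta})$. Summing over $d'\le DX^{-\theta^2}$ gives $o(D)$, as required.

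**Step 4: conclusion.** Let $\theta\to0$, and use (6.1) together with the lower bound of Lemma 2.3. We find that $r_2(E)\le1$ for a proportion $1-o(1)$ of $\mathcal E(X)$, and that the average of $w(E)$ tends to $0$. Since $(-1)^{r_2(E)}=w(E)$, each of the values $r_2=0$ and $r_2=1$ has density $1/2$. Theorem 2.2 completes the proof. $\square$
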